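# Dehn twists and ADE braid groups in closed symplectic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every closed minimal symplectic four-manifold other than $S^2\times S^2$, the Dehn twists along an ADE configuration of Lagrangian spheres generate a copy of the Artin group in the symplectic mapping class group. In particular, every Dehn twist in such a manifold has infinite order. The same holds in all higher dimensions for closed Calabi–Yau and symplectically aspherical manifolds. The proof extends to closed manifolds the splitting of fixed point Floer cohomology that Jeffs, Yao and Zhao obtained for Liouville domains.

## 1. Introduction

Let $(M^{2n},\omega)$ be a closed connected symplectic manifold, $n\ge2$, and let $\Gamma$ be a Dynkin diagram of type A, D or E. A *$\Gamma$-configuration* consists of Lagrangian spheres $L_1,\dots,L_m$, one for each vertex. Adjacent spheres meet transversely in one point, and the others are disjoint. The Dehn twists define a homomorphism from the Artin group,
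$$\rho:B_\Gamma\to\pi_0\mathrm{Symp}(M,\omega),\qquad \sigma_i\mapsto[\tau_{L_i}].$$
For $n\ge3$ we frame the spheres as vanishing cycles, using the local model of §2. For a single sphere every framing arises in this way.

**Problem.** Is $\rho$ injective?

For four-manifolds this is Question 1.1 of [ME]. For $\Gamma=A_1$ it asks whether a Dehn twist has infinite order. Some hypothesis is needed, since $\tau_L^2$ is trivial for the antidiagonal in $S^2\times S^2$ [S2].

### Previous results

In the exact Milnor fibre, faithfulness is due to Khovanov–Seidel [KS] in type A. In types D and E it follows from the algebraic theorems of Brav–Thomas [BT] and Nordskova–Volkov [NV]; see also [GWX]. For closed manifolds, the best results I know are the following.

* Seidel proved that $\tau_L^2\ne1$ in minimal four-manifolds with $b_1=0$ and $b_2\ge3$ that are not rational or ruled. He proved infinite order for K3 and Enriques surfaces containing two disjoint Lagrangian spheres, and faithfulness for certain $A_m$-chains in certain K3 surfaces [S1, S2].
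* Tonkonog [To] proved infinite order for vanishing cycles in many hypersurfaces of Grassmannians, and in divisors of other varieties with a suitable involution.
* Muñoz-Echániz [ME] proved infinite order for every Lagrangian sphere in a symplectic K3 surface. For K3 surfaces he also proved an abelianised form of faithfulness.
* Gong–Wang–Xue [GWX] proved exponential Floer growth for particular words in ADE twists on polarised K3 surfaces.

Even infinite order has remained open for general minimal four-manifolds. Du asks about it for a class of manifolds with $b^+>1$ [Du, Question 1.3].

### New results

**Theorem A.** *Let $M$ be a closed minimal symplectic four-manifold not diffeomorphic to $S^2\times S^2$. Then $\rho$ is injective for every ADE configuration in $M$. In particular, every Dehn twist has infinite order in $\pi_0\mathrm{Symp}(M,\omega)$.*

Squared twists are smoothly trivial in dimension four. So the pure Artin group embeds in the kernel of $\pi_0\mathrm{Symp}(M)\to\pi_0\mathrm{Diff}(M)$.

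Theorem A follows from a more general statement. Below, "rational or ruled" includes blow-ups, and an *exceptional class* is the class of an embedded symplectic sphere of square $-1$.

**Theorem B.** *The homomorphism $\rho$ is injective in each of the following cases.*

* **(a)** *$n=2$, $M$ is not rational or ruled, and every $[L_i]$ is orthogonal to every exceptional class.*
* **(b)** *$n\ge3$, and every $A\in\pi_2(M)$ with $\omega(A)>0$ has $c_1(A)=0$ or $c_1(A)\le1-n$.*

Case (b) includes all manifolds for which $c_1$ or $\omega$ vanishes on $\pi_2$. The spheres may be null-homologous.

**Corollary C.** *Let $M^4$ be closed and not rational or ruled. If $\rho$ is not injective, then $\Gamma$ has type A and each $[L_i]$ is a difference of two exceptional classes.*

This also answers Du's question affirmatively (§6). We do not decide the remaining case of Corollary C, or the case of non-minimal rational and ruled surfaces.

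### Method

Jeffs, Yao and Zhao [JYZ] show that the fixed point Floer complex of a Dehn twist in a Liouville domain splits into a local part and a Morse part. They do so by confining holomorphic curves, building on [AS, He, GT]. Their confinement uses Stokes' theorem outside the twist region, which is unavailable in a closed manifold.

We confine curves differently. Shrink the twist region to an ADE singular point. An escaping curve then becomes a rational curve through that point, and the hypotheses exclude such curves (§3). The index count is related to the Viterbo–Eliashberg neck-stretching argument [EGH, §1.7] and to McLean's work on discrepancies [ML].

Confinement of strips shows that $\ker\rho$ is central (§4). Confinement of cylinders gives a splitting as in [JYZ], below any prescribed energy, and this detects the centre (§§5–6).

## 2. Background

### The local model

Let $V\subset\mathbb C^{n+1}$ be the weighted homogeneous hypersurface singularity of type $\Gamma$, with link $Y=V\cap S^{2n+1}$. Let $r:V\setminus0\to(0,\infty)$ equal $1$ on $Y$ and have degree two under weighted dilation. The form $\lambda=-dr\circ i$ makes $V\setminus0$ the symplectization of $Y$, with Liouville field $r\partial_r$. The function $r$ is strictly plurisubharmonic, and the Reeb field $R$ is periodic.

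Let $(\widehat W,\lambda)$ be the completed plumbing of copies of $T^*S^n$ along $\Gamma$. Its skeleton is $S=\bigcup L_i$, and its Liouville flow preserves each $L_i$. It is simply connected and has $c_1=0$. It is Liouville deformation equivalent to the Milnor fibre of $V$, with the $L_i$ as a distinguished basis of vanishing cycles; see [EL, LU].

We can therefore identify $\widehat W\setminus S$ with $V\setminus0$, preserving $\lambda$. Put $r=0$ on $S$ and $W_c=\{r\le c\}$. By the Weinstein neighbourhood theorem, after rescaling the identification, we may assume $W:=W_1\subset M$. Extend $r$ to a Morse function on $M\setminus S$ with $r>1$ outside $W$.

We use the following known facts.

**(L1)** Successive blow-ups of double points give a resolution $\widetilde V\to V$, with exceptional set $D$. By adjunction each blow-up has discrepancy $n-2$. Hence the canonical divisor $\Delta$ of $\widetilde V$ is supported on $D$, and every component of $D$ has coefficient at least $n-2$.

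**(L2)** If $n\ge3$, then $Y$ is simply connected. If $n=2$, then $W$ is diffeomorphic, relative to its boundary, to $\{r\le1\}\subset\widetilde V$. This is Brieskorn's simultaneous resolution [Br].

**(L3)** A positive power of $\tau_{L_1}\cdots\tau_{L_m}$ is isotopic in $\mathrm{Symp}_c(W)$ to a nonzero power of the boundary twist $\chi$ [S1, §4c; AA]. Here $\chi$ is the time-one map of a function of $r$ that vanishes for small $r$ and has slope equal to the Reeb period near $\partial W$.

**(L4)** The symplectic cohomology $SH^*(\widehat W;\mathbb C)$ is infinite-dimensional. Lekili–Ueda compute it for all $\Gamma$ and all $n\ge2$ [LU].

**(L5)** Let $\mathcal D$ be the $\mathbb Z$-graded derived Fukaya category of $W$ over $\mathbb F_2$. On objects, $\tau_{L_i}$ acts as the spherical twist $T_{L_i}$ [S3, Corollary 17.17]. The action $\beta\mapsto T_\beta$ of $B_\Gamma$ on $\mathcal D$ generated by these functors is faithful [NV].

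**(L6)** The centre of $B_\Gamma$ is infinite cyclic and contains a positive power of $\sigma_1\cdots\sigma_m$ [BS].

**Lemma 1 (shrinking).** *Let $\phi\in\mathrm{Symp}_c(W)$, and let $\Phi^\kappa$ be the Liouville flow. For $\kappa\geq 0$, the maps $\phi_\kappa=\Phi^{-\kappa}\phi\,\Phi^\kappa$ are supported in the interior of $W_{e^{-\kappa}}$. They form a Hamiltonian isotopy of finite total Hofer length.*

*Proof.* Since $H^1_c(\widehat W;\mathbb R)=0$, the generating vector field at $\kappa=0$ has a compactly supported Hamiltonian $P$. At time $\kappa$ the Hamiltonian is $e^{-\kappa}P\circ\Phi^\kappa$. ∎

### Four-manifolds

We need two consequences of the work of McDuff, Taubes, Li and Liu; see [MS1], [Li] and [We, Chapter 7].

**(F1)** Suppose a closed symplectic four-manifold contains a connected embedded symplectic surface $C$ with $c_1(C)\ge1$ that is not an exceptional sphere. Then it is rational or ruled.

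**(F2)** Being rational or ruled depends only on the oriented diffeomorphism type. In any other closed symplectic four-manifold, the exceptional classes $e_1,\dots,e_k$ are pairwise orthogonal, and every smoothly embedded sphere of square $-1$ has class $\pm e_a$ for some $a$.

### Floer conventions

In §§3–5 we assume (a) or (b). Both imply that no $A\in\pi_2(M)$ has
$$\omega(A)>0\quad\text{and}\quad 2-n\le c_1(A)<0. \tag{1}$$
Consequently, generic families of almost complex structures with at most three parameters have no spheres of negative Chern number, and sphere bubbling has codimension two. Classical Floer theory therefore applies [HS, MS2, S4].

Our sign convention is $\iota_{X_H}\omega=-dH$. We write $\Lambda$ for the Novikov field of series $\sum a_jq^{w_j}$, with $w_j\to+\infty$, over a field of characteristic two. The valuation $\mathrm{val}$ of a series, vector or matrix is the least exponent occurring in it.

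## 3. Confinement

Let $\widetilde M=(M\setminus S)\cup D$ be the closed manifold obtained by gluing in the resolution. Choose an $\omega$-compatible $J$ on $M\setminus S$ that equals $i$ on $W\setminus S$. It extends over $\widetilde M$. We fix $J$ generic outside $W$, so that every simple $J$-sphere in $\widetilde M$ that meets $\{r>1\}$ is regular.

**Lemma 2.** *Every $J$-holomorphic sphere in $\widetilde M$ that meets $D$ is contained in $D$.*

*Proof.* Let $u$ be a counterexample, which we may assume simple, and let $C$ be its class. It must meet $\{r>1\}$, since otherwise it would project to a nonconstant compact curve in $\mathbb C^{n+1}$. Thus $u$ is regular, and
$$c_1(C)\ge3-n. \tag{2}$$

*Case (a).* We first construct a symplectic form on $\widetilde M$ taming $J$. Take a convex nondecreasing function $f$ that is constant near $0$ and has $f(r)=r$ for $r\ge1/2$. Replace $\omega$ on $\{r\le1\}$ by $-d(d(f(r))\circ i)$. This form is semipositive and vanishes near $D$. A Kähler form on $\widetilde V$ is exact away from $D$, because $H^2(Y;\mathbb R)=0$. Cut off its primitive in $\{2/3<r<1\}$, and add a small multiple of the resulting closed form. The sum tames $J$.

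By (L2) there is an oriented diffeomorphism $\widetilde M\cong M$. It takes the classes of the components of $D$ into the span of the $[L_i]$. By (F2), $\widetilde M$ is not rational or ruled.

Perturb $u$ to a positively immersed symplectic sphere and smooth its double points. This gives a connected embedded symplectic surface in class $C$. By (2) and (F1), $C$ is an exceptional class. By (F2) and hypothesis (a), $C$ is orthogonal to every component of $D$. This contradicts positivity of intersections.

*Case (b).* Take a small regular value $c$ of $r\circ u$. By the maximum principle, $\{r\circ u\le c\}$ is a union of discs. Since $Y$ is simply connected, we can replace them by discs in $W\setminus S$. We obtain a spherical class $A$ in $M\setminus S$.

The area of each new disc is the integral of $\lambda=-dr\circ i$ over its boundary. This is the integral of the outward derivative of $r\circ u$, so it is positive. Hence $\omega(A)>0$.

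The class $C-A$ is supported in the resolution, and $\Delta\cdot A=0$. By (L1) and (2),
$$c_1(A)=c_1(C)+\Delta\cdot C\ge(3-n)+(n-2)=1.$$
This contradicts (b). ∎

**Proposition 3.** *For each $E>0$ there is $\epsilon_0(E)\in(0,1)$ with the following property. If $0<c\le\epsilon_0(E)$, there is no $J$-holomorphic map $u:\Sigma\to\{r\ge c\}$ of area at most $E$ such that $\Sigma$ is compact, connected and of genus zero, and*
$$u^{-1}\{r=c\}=\partial\Sigma\ne\emptyset.$$

*Proof.* Suppose there are such curves $u_k$ with $c_k\to0$. By the maximum principle, each meets $\{r=1\}$.

We apply exhaustive Gromov compactness [FH, Theorem 1]. It concerns proper holomorphic curves in an exhausting sequence of open subsets of an almost Hermitian manifold. If their areas and genera are locally uniformly bounded, a subsequence Gromov converges over compact regions to a proper nodal curve without boundary. No bound on the number of ends is required.

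We obtain a nonempty proper nodal curve in $M\setminus S$ whose irreducible components have genus zero. It has no compact connected component, because each $\Sigma_k$ is connected with nonempty boundary.

Every compact nonconstant irreducible component meets the compact set $\{r\ge1\}$. By properness there are only finitely many of these. If all irreducible components were compact, then every connected component would have compact image, and hence be compact. So there is a noncompact irreducible component $v:\Sigma\to M\setminus S$.

By the proper mapping theorem, $v(\Sigma)\cap\{r<1\}$ is a one-dimensional analytic subset of the punctured unit ball in $\mathbb C^{n+1}$. By the Remmert–Stein theorem its closure is analytic. Near $0$ it is therefore a finite disjoint union of punctured discs.

Over each punctured disc, $v$ is a proper branched cover of some finite degree $d$. The preimage of a generic closed subannulus has genus zero and at most $2d$ boundary circles. By the Riemann–Hurwitz formula it contains at most $2d-2$ ramification points. Thus the cover is unbranched near the puncture.

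It follows that $\Sigma$ is a finitely punctured sphere, and that $v$ tends to $0\in V$ at each puncture. Holomorphic discs lift through blow-ups. So $v$ extends to a sphere in $\widetilde M$ that meets $D$ and is not contained in it. This contradicts Lemma 2. ∎

**Corollary 4.** *Let $0<\epsilon<\epsilon_0(E)$. Let $u:\Sigma\to M$ be a continuous map from a compact connected Riemann surface of genus zero, with $u(\partial\Sigma)\subset W_\epsilon$. Suppose that on $u^{-1}(M\setminus W_\epsilon)$ it is $J$-holomorphic, with area at most $E$. If $u$ is nonconstant and meets $\{r<\epsilon_0(E)\}$, then its image lies in $W_\epsilon$.*

*Proof.* Suppose not. By strict plurisubharmonicity, $r\circ u$ is not a constant in $(\epsilon,\epsilon_0)$. So it attains a regular value $c$ in that interval. A component of $\{r\circ u\ge c\}$ with nonempty boundary contradicts Proposition 3. ∎

## 4. The kernel is central

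Fix $L=L_i$. For an exact Lagrangian $K\subset W$, let $hf(L,K)$ be the total dimension of Floer cohomology over $\mathbb F_2$, computed in $\widehat W$.

**Proposition 5.** *Suppose $\phi,\psi\in\mathrm{Symp}_c(W)$ are joined by a symplectic isotopy of $M$. Then*
$$hf(L,\phi L)=hf(L,\psi L).$$
*If $\phi=\mathrm{id}$, then the track of any point of $W$ under the isotopy, closed up by a path in $W$, is contractible in $M$.*

*Proof.* We use continuation maps with an energy cutoff, following Chekanov [Ch].

*Choice of constants.* Perturb $\phi$ and $\psi$ so that $K=\phi L$ and $K'=\psi L$ are transverse to $L$. By Lemma 1 we may shrink both maps into any $W_\epsilon$. This preserves transversality and scales the actions of intersection points down.

Let $g_s$ be the resulting symplectic isotopy from the identity to $\psi\phi^{-1}$. Since $K$ is simply connected, the Lagrangian isotopy $g_sK$ is generated by functions $h_s$ on $g_sK$. By Lemma 1 there is a constant $h$, **independent of $\epsilon$**, such that
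$$\int\max|h_s|\,ds\le h-1$$
and all points of $L\cap K$ and $L\cap K'$ have action in $[-h,h]$. Put $E=8h$, and only then fix $\epsilon<\epsilon_0(E)$.

*The complexes.* Choose families $J_t,J'_t$, for $t\in[0,1]$, that equal $J$ outside $W_\epsilon$ and satisfy
$$J'_0=J_0,\qquad J'_1=(g_1)_*J_1.$$
Choose them regular for strips in $W_\epsilon$ with boundary on $(L,K)$ and $(L,K')$ respectively. By Corollary 4, all Floer strips in $M$ of area at most $E$ lie in $W_\epsilon$. By the maximum principle, so do all Floer strips in $\widehat W$. Let $(C,d)$ and $(C',d')$ be the two exact Floer complexes, with strips weighted by $q^{\mathrm{area}}$.

*Continuation.* Consider strips with boundary on $L$ and on the moving Lagrangian $g_sK$. Use $J_0$ along the first boundary component and $(g_s)_*J_1$ along the second. In the interior use generic almost complex structures on $M$, together with a small generic compactly supported Hamiltonian term. Treat the reverse isotopy in the same way. Do likewise for the usual homotopy from their concatenation to the constant data.

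Give a solution $u$ the weight $q^{w(u)}$, where $w(u)$ is its topological energy. This quantity is homotopy invariant and additive under gluing. It differs from the geometric energy by at most $h$ for the continuation maps, and by at most $2h$ for the homotopy. Count only solutions with $w(u)\le E-2h$. Their geometric energy is at most $E$.

There is no bubbling at the boundary. Indeed, after applying $g_s^{-1}$ if necessary, a bubble tree there would contain a nonconstant $J_0$- or $J_1$-holomorphic disc or sphere meeting $L$ or $K$. By Corollary 4 it would lie in the exact manifold $W_\epsilon$, which is impossible.

Strips that break off lie in $W_\epsilon$ and are regular. Interior sphere bubbles have codimension two by the condition on classes (1). This includes bubbles over the ends of the strip: they avoid $W_\epsilon$ by Corollary 4, so they are spheres for the generic structure $J$.

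Compactness and gluing now give maps $F:C\to C'$, $G:C'\to C$ and $U:C\to C$ with $\mathrm{val}\,F,\mathrm{val}\,G\ge-h$. They satisfy
$$d'F=Fd,\qquad dG=Gd',\qquad GF=1+dU+Ud \tag{3}$$
up to errors of valuation greater than $E-3h$.

*Ranks.* Rescale the generators by their actions, so that $d$ and $d'$ have entries in $\mathbb F_2$. Then $F$ and $G$ have valuation at least $-3h$, and the errors in (3) have valuation greater than $E-5h$.

Choose deformation retractions over $\mathbb F_2$ of both complexes onto their cohomology. Call the inclusions $\iota,\iota'$ and the projections $p,p'$. Substituting $\iota'p'=1+d'k'+k'd'$ and using (3), we get
$$(pG\iota')(p'F\iota)=1+(\text{terms of valuation}>E-8h=0).$$
This matrix is invertible, so $hf(L,K)\le hf(L,K')$. Symmetry gives equality.

Finally, if $\phi$ was the identity then $hf(L,K)=2$. So $F\ne0$, and a continuation strip exists. Its boundary is a contractible loop, made of a path in $L$ and a path $s\mapsto g_s(\gamma(s))$ with $\gamma$ in $K$. Since $W$ is connected and simply connected, this loop is freely homotopic to the closed-up track of any point of $W$. ∎

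**Proposition 6.** *The kernel of $\rho$ is central in $B_\Gamma$.*

*Proof.* The argument is a rank count in the spirit of Keating [Ke]. Let $\beta\in\ker\rho$, $L=L_i$ and $X=T_\beta L$. By Proposition 5 and Poincaré duality,
$$\dim\mathrm{Hom}^*(L,X)=\dim\mathrm{Hom}^*(X,L)=2.$$
The element $\beta^{-1}\sigma_i\beta\sigma_i^{-1}$ also lies in $\ker\rho$, and $T_L^{-1}L$ is a shift of $L$. So Proposition 5 also gives $\dim\mathrm{Hom}^*(X,T_LX)=2$.

The definition of $T_L$ gives an exact triangle
$$\mathrm{Hom}^*(L,X)\otimes\mathrm{Hom}^*(X,L)\xrightarrow{\ \circ\ }\mathrm{Hom}^*(X,X)\longrightarrow\mathrm{Hom}^*(X,T_LX).$$
The three dimensions are $4$, $2$ and $2$. Hence composition has rank two and is surjective.

Since $\mathrm{Hom}^0(X,X)=\mathbb F_2$, the identity of $X$ factors through a shift of $L$. Since $\mathrm{Hom}^0(L,L)=\mathbb F_2$, the object $X$ is isomorphic to that shift. Therefore
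$$T_\beta T_LT_\beta^{-1}\cong T_X\cong T_L.$$
By (L5), $\beta$ commutes with $\sigma_i$. This holds for every $i$. ∎

## 5. Fixed point Floer cohomology

For $\phi\in\mathrm{Symp}_c(W_\epsilon)$, consider the equation
$$\partial_su+J_t(\partial_tu-X_{H_t})=0,\qquad u(s,t)=\phi(u(s,t+1)), \tag{4}$$
where $H_{t+1}=H_t\circ\phi$ and $J_{t+1}=\phi^*J_t$.

On $\widehat W$, take regular data equal to $(\delta r,i)$ outside $W_\epsilon$, with $\delta>0$ small. The maximum principle keeps all trajectories in $W_\epsilon$. The resulting group $HF(W,\phi)$, over $\mathbb F_2$, depends only on the compactly supported symplectic isotopy class of $\phi$ [Ul].

**Proposition 7.** *There is a constant $C_0=C_0(M,W)$ such that $\dim HF(W,\phi)\le C_0$ for every $\phi\in\mathrm{Symp}_c(W)$ that is symplectically isotopic to the identity in $M$.*

### 5.1 An upper bound in $M$

The isotopy in Proposition 7 may have nonzero flux. After a homotopy relative to its endpoints, it is generated by one-periodic closed forms $\theta_t$ in a fixed cohomology class [LO, Lemma 2.1].

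Let $\Pi=H_1(M;\mathbb Z)/\text{torsion}$, and take the ground field of $\Lambda$ to be the fraction field of $\mathbb F_2[\Pi]$. For regular data, let $CF(\theta)$ be the Floer complex generated by the contractible orbits. A trajectory $u$ of energy $E(u)$ has weight $z^{[u]}q^{E(u)}$. Here $[u]\in\Pi$ is the class of $u(\cdot,0)$, closed up by reference paths to a base point in $W$. For points of $W$ we take the reference paths in $W$.

The next lemma and its proof are due to Lê and Ono [LO, On]. We include the argument for our choice of coefficients.

**Lemma 8.** *If $M$ has a Morse function with $\mu$ critical points, then $\dim_\Lambda HF(\theta)\le\mu$.*

*Proof.* By continuation, the dimension depends only on $[\theta]\in H^1(M;\mathbb R)$. For $[\theta]=0$ it is at most $\mu$. It suffices to show that it is locally constant along every line in $H^1(M;\mathbb R)$.

Fix regular data $\theta_t$ and a class $a$. Represent $a$ by closed forms $a_t$ vanishing near $x(t)$ for each contractible orbit $x$. By the Arzelà–Ascoli theorem, a contractible loop $y$ with $\|\dot y-X_\theta\|_{L^2}$ sufficiently small stays where $a_t$ vanishes. In particular, $\theta+\eta a$ has the same contractible orbits as $\theta$ for small $\eta$.

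Let $u$ solve Floer's equation for $\theta+\eta(s)a$, with $\sup|\eta|$ small. For each $s$, either $a_t$ vanishes along $u(s,\cdot)$, or $\|\partial_su(s,\cdot)\|_{L^2}$ exceeds a fixed positive constant. Hence
$$\iint|a_t(\partial_su)|\le C\,E(u).$$
Let $w(u)$ be the integral along $u$ of the action one-form of $\theta$. It is a homotopy invariant, and it differs from $E(u)$ by at most $C\sup|\eta|\,E(u)$. So $E(u)/2\le w(u)\le2E(u)$.

This bound gives the compactness needed for continuation maps and homotopies weighted by $w$. Thus $CF(\theta)$ is homotopy equivalent to $CF(\theta+\eta a)$ with its weights changed from $E$ to $w$.

Up to rescaling the generators, that change of weights is the substitution $z^\gamma\mapsto z^\gamma q^{\pm\eta\langle a,\gamma\rangle}$. The substitution is injective on monomials, and the series converge for both weights. It therefore preserves the vanishing of each minor of the differential, and hence its rank. ∎

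### 5.2 Choice of data

Fix $\phi$ as in Proposition 7, and shrink it into $W_\epsilon$ by Lemma 1. The value of $\epsilon$ is chosen below. Choose a sequence of regular data $(H^\nu,J^\nu)$ for (4) on $M$ such that:

* $H^\nu\to0$ in $C^\infty$, $|H^\nu|\le1$, and $H^\nu=\delta_\nu r$ outside $W_\epsilon$, with $\delta_\nu>0$;
* $J^\nu\to J^\infty$ in $C^\infty$, where $J^\infty_t=J$ outside $W_\epsilon$;
* $J^\nu_t=J$ on $\{\epsilon\le r\le5\epsilon\}$.

The last condition does not obstruct regularity, since this shell contains no orbit and no nonconstant sphere. For large $\nu$, each generator either lies in $W_\epsilon$ or is one of the $c_0$ critical points of $r$ outside $W$. Call these generators *inner* and *outer*. The number $c_0$ does not depend on $\phi$.

Let $g_t$ be the isotopy from the identity to $\phi$, extended by $g_{t+1}=g_t\phi$. The substitution $u\mapsto g_t\circ u$ turns (4) into the periodic Floer equation of §5.1. By Proposition 5, every inner generator becomes a contractible orbit. Let $d$ be the differential of the resulting complex.

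By Lemma 1, the generating forms of all these complexes differ from those of one fixed regular complex by exact forms $dP_t$. Here $\int\max|P_t|\,dt\le h$, with $h$ independent of $\epsilon$ and $\nu$. We claim there is $b>0$, also independent of $\epsilon$ and $\nu$, such that
$$\text{every }y\in\operatorname{im}d\text{ equals }dx\text{ for some }x\text{ with }\mathrm{val}\,x\ge\mathrm{val}\,y-b. \tag{5}$$

This is Usher's boundary depth estimate [Us]. The fixed complex satisfies (5) with some constant $b_*$, by linear algebra. The continuation maps $G$ to it and $F$ from it have valuation at least $-h$. A homotopy $U$ from $FG$ to $1$ has valuation at least $-2h$. If $x'$ is a primitive of $Gy$ as in (5), then $Fx'+Uy$ is a primitive of $y$. So $b=b_*+2h$ works.

Now fix $\epsilon$ with $5\epsilon<\epsilon_0(b)$.

### 5.3 Confinement of cylinders

**Lemma 9.** *For large $\nu$, every trajectory of energy at most $b$ between inner generators lies in $W_\epsilon$.*

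*Proof.* Let $N=\{2\epsilon\le r\le5\epsilon\}$. Solutions of (4) are periodic in $t$ wherever they lie outside $W_\epsilon$.

*Step 1: on $u^{-1}(N)$, the derivative $|du|$ tends to zero as $\nu\to\infty$, uniformly over trajectories of energy at most $b$.*

Otherwise there are trajectories $u_\nu$ and points $z_\nu$ with $u_\nu(z_\nu)\in N$ and $|du_\nu(z_\nu)|$ bounded below. After translating and passing to a subsequence, $z_\nu\to z$. We may also assume that $u_\nu$ converges modulo bubbling to a twisted $J^\infty$-holomorphic cylinder $v$. The total area of the limit is at most $b$.

If bubbling occurred at $z$, a nonconstant sphere in the bubble tree would meet $N$. This contradicts Corollary 4. So $v(z)\in N$ and $dv(z)\ne0$.

Since $v$ has finite energy, $|dv|\to0$ at both ends. Suppose an end has a limit point $p\notin W_\epsilon$. Then a sequence of circles $v(s_k,\cdot)$ converges to $p$. The annuli between consecutive circles have area tending to zero. By the monotonicity lemma they also converge to $p$, so the puncture is removable. At any other end, $\limsup r\circ v\le\epsilon$.

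After filling in the removable punctures, the set $\{r\circ v\ge c\}$ is therefore compact for every $c>\epsilon$. The function $r\circ v$ is nonconstant near $z$, so it attains a regular value $c\in(\epsilon,\epsilon_0(b))$. This contradicts Proposition 3.

*Step 2: for large $\nu$, a trajectory of energy at most $b$ whose limit at $s=-\infty$ is inner stays in $\{r<4\epsilon\}$.*

Otherwise there are $t_0$ and $s_0<s_1$ such that $r(u(s,t_0))$ runs from $3\epsilon$ to $4\epsilon$ on $[s_0,s_1]$, staying between those values. By Step 1, for $s\in[s_0,s_1]$ the loops $u(s,\cdot)$ lie in $N$ and have length $o(1)$ as $\nu\to\infty$. Put
$$\bar r(s)=\int_0^1r(u(s,t))\,dt,\qquad \ell(s)=\int_0^1\lambda(\partial_tu)\,dt.$$
On $N$ we have $\lambda=-dr\circ J$ and $X_{H^\nu}=\delta_\nu R$. Equation (4) gives
$$\bar r'=\ell-\delta_\nu\bar r,\qquad \bar r''=\int_0^1|\partial_su|^2\,dt.$$
The isoperimetric inequality for short loops gives
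$$|\ell|\le C\int_0^1|\partial_tu|^2\,dt\le C'(\bar r''+\delta_\nu^2),$$
with constants independent of $\nu$. Since $\bar r\ge2\epsilon$, for large $\nu$ we get
$$\bar r'\le C'\bar r''+C'\delta_\nu^2-2\epsilon\delta_\nu\le C'\bar r''.$$
Integrating, and using Step 1 to bound $\bar r'$, we obtain
$$\epsilon-o(1)\le\bar r(s_1)-\bar r(s_0)\le C'\big(\bar r'(s_1)-\bar r'(s_0)\big)=o(1).$$
This is a contradiction.

A trajectory as in the lemma therefore lies in $W_{4\epsilon}$. The maximum principle then puts it in $W_\epsilon$. ∎

### 5.4 Proof of Proposition 7

Fix a large $\nu$, and let $I$ be the number of inner generators. Let $d_W$ be the weighted count of trajectories contained in $W_\epsilon$. These have $[u]=0$, and their energies are differences of actions. So after rescaling generators, $d_W$ is the differential computing $HF(W,\phi)$. Hence
$$\dim HF(W,\phi)=I-2\operatorname{rank}d_W.$$

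Let $\hat d$ be the matrix obtained from $d$ by replacing its inner-to-inner block with $d_W$. By Lemma 9, $\mathrm{val}(d-\hat d)>b$.

By (5), the nonzero entries in the Smith normal form of $d$, over the valuation ring of $\Lambda$, have valuation at most $b$. The square block that they form remains invertible over $\Lambda$ after any perturbation of valuation greater than $b$. Therefore
$$\operatorname{rank}d\le\operatorname{rank}\hat d\le\operatorname{rank}d_W+2c_0.$$
The second inequality holds because there are at most $c_0$ outer rows and $c_0$ outer columns. By Lemma 8,
$$\mu\ge I-2\operatorname{rank}d\ge\dim HF(W,\phi)-4c_0.$$
Take $C_0=\mu+4c_0$. ∎

## 6. Proofs of the main results

**Proof of Theorem B.** Suppose $\ker\rho\ne1$. By Proposition 6 and (L6), the kernel contains a nonzero power of $\sigma_1\cdots\sigma_m$. By (L3), some power $\chi^k$ with $k>0$ is symplectically isotopic to the identity in $M$. Proposition 7 gives
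$$\dim HF(W,\chi^{jk})\le C_0\qquad\text{for all }j\ge1.$$

Let $T$ be the Reeb period. Compose solutions of (4) with the Hamiltonian flow that defines $\chi^{jk}$. This identifies $HF(W,\chi^{jk})$ with the Floer cohomology of a Hamiltonian on $\widehat W$ of slope $jkT+\delta$, as in [Ul].

By universal coefficients, these Hamiltonian Floer groups have dimension at most $C_0$ over $\mathbb C$ as well. Their direct limit is $SH^*(\widehat W;\mathbb C)$, which therefore has dimension at most $C_0$. This contradicts (L4). ∎

**Proof of Theorem A.** A Lagrangian sphere in a four-manifold has square $-2$. Apart from $S^2\times S^2$, the minimal rational or ruled manifolds are $\mathbb{CP}^2$ and the sphere bundles over surfaces of positive genus. None has a spherical class of negative square. So if $M$ contains a configuration, it is not rational or ruled. It has no exceptional classes, and Theorem B(a) applies. ∎

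**Proof of Corollary C.** Suppose $j=e_a\cdot[L_i]\ne0$. The twist $\tau_{L_i}$ takes $e_a$ to another exceptional class $e_b=e_a+j[L_i]$. By (F2),
$$-2j^2=(e_b-e_a)^2=-2,$$
so $[L_i]=\pm(e_a-e_b)$.

Thus each $[L_i]$ is either a difference of exceptional classes or orthogonal to all of them. Adjacent spheres have intersection number $\pm1$, so they are of the same kind. If $\rho$ is not injective, Theorem B(a) and the connectedness of $\Gamma$ show that every $[L_i]$ is a difference.

Suppose $\Gamma$ has a trivalent vertex, with class $e_a-e_b$. Each of its three neighbours involves $e_a$ or $e_b$. Two of them then involve the same class, so they are not orthogonal. But these two spheres are disjoint. Hence $\Gamma$ has type A. ∎

**Du's question.** In [Du, Question 1.3], $b^+(M)>1$, and $[L]$ is the class of a $(-2)$-sphere $C$ that is symplectic for a form $\omega'$ with $\omega'(C)\ge K_{\omega'}\cdot[\omega']$.

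Suppose $\tau_L$ has finite order. By Corollary C, (F2) and $K_{\omega'}\cdot C=0$, we have $[C]=e_a-e_b$ for two $\omega'$-exceptional classes. Taubes' inequality $K\cdot[\omega]\ge0$ [Ta], applied to the minimal model, gives
$$K_{\omega'}\cdot[\omega']\ge\sum_c\omega'(e_c)>\omega'(C).$$
This is a contradiction, so $\tau_L^2$ has infinite order.
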